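\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}{Problem}

\newcommand{\e}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathfrak X}
\newcommand{\Sch}{\mathcal S}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\spa}{\operatorname{span}}

\begin{document}

\title{A weak Hilbert space with expanders in every subspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a weak Hilbert space such that one fixed expander embeds weakly into each of its infinite dimensional subspaces. It follows that no such subspace has a unit ball that embeds uniformly into Hilbert space, and that none embeds, even coarsely, into a Banach lattice of finite cotype. We also show that every expander of logarithmic girth embeds coarsely into some weak Hilbert space.
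\end{abstract}

\maketitle

\section{Introduction}

Weak Hilbert spaces are the Banach spaces in which a fixed proportion of every finite dimensional subspace behaves as it would in a Hilbert space. Call a subspace $F$ of $X$ \emph{$C$-Euclidean} if its Banach--Mazur distance to $\ell_2^{\dim F}$ is at most $C$, and \emph{$C$-complemented} if it is the range of a projection on $X$ of norm at most $C$. Then $X$ is a \emph{weak Hilbert space} if, for some $\delta,C>0$, each finite dimensional $E\subset X$ has a $C$-Euclidean, $C$-complemented subspace of dimension at least $\delta\dim E$. The class was introduced by G. Pisier \cite{Pi1}, following his work with V. Milman \cite{MP}, and is treated in the book \cite{Pi2}. Its members are superreflexive, have the approximation property, and have type $2-\e$ and cotype $2+\e$ for every $\e>0$.

A basic question is how far the global geometry of such a space can be from Hilbertian. W.B. Johnson's example \cite{Jo} contains no copy of $\ell_2$. There are examples with no unconditional basis \cite{Ko}, and one that is a nontrivial twisted Hilbert space \cite{Su}. S.A. Argyros, K. Beanland and Th. Raikoftsalis \cite{ABR} built a weak Hilbert space in which no block subspace is isomorphic to a proper subspace of itself. They recorded two problems of P. Casazza: whether a weak Hilbert space can fail to embed into a space with an unconditional basis, and whether it can be hereditarily indecomposable. It is also asked in \cite{ACK} whether every weak Hilbert space embeds into a Banach lattice of finite cotype. The spaces of \cite{Jo,ABR,ACK} are such lattices, so by the theorem of E. Odell and Th. Schlumprecht \cite{OS} their unit balls are uniformly homeomorphic to that of $\ell_2$. We show that even this nonlinear resemblance to Hilbert space can fail, and can fail in every subspace.

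\begin{thm}\label{A}
There are a Banach space $\X$ with a Schauder basis and an expander $(\Lambda_i)$ with the following properties, where $Y$ is any infinite dimensional closed subspace of $\X$.
\begin{enumerate}
\item $\X$ is a weak Hilbert space.
\item $(\Lambda_i)$ embeds weakly into $Y$.
\item The unit ball of $Y$ does not embed uniformly into a Hilbert space.
\item $Y$ embeds neither uniformly nor coarsely into a Banach lattice of finite cotype.
\item $Y$ is not isomorphic to a subspace of a quotient of a $\theta$-Hilbertian space, for any $\theta>0$.
\end{enumerate}
\end{thm}

All spaces are real, and graphs carry their path metric $\rho$. An \emph{expander} is a sequence of finite connected regular graphs of a fixed degree whose sizes tend to infinity and whose spectral gaps are bounded below. A sequence $(G_i)$ \emph{embeds weakly} into $Y$ if there are $1$-Lipschitz maps $f_i:G_i\to Y$ such that
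\[
\lim_i\ \sup_{y\in Y}\ \frac{|\{u\in G_i:\|f_i(u)-y\|\le R\}|}{|G_i|}=0\qquad\text{for every }R.
\]
It \emph{embeds coarsely} if there are $1$-Lipschitz maps with $\|f_i(u)-f_i(v)\|\ge\omega(\rho(u,v))$, for a single function $\omega$ tending to infinity. For $\theta$-Hilbertian spaces, which are obtained by complex interpolation with a Hilbert space, see \cite{Pi3}.

Property (4) answers the question from \cite{ACK}. It also shows that $\X$ has no unconditional basic sequence. Hence $\X$ does not embed into a space with an unconditional basis, and by W.T. Gowers' dichotomy \cite{Go} it has a hereditarily indecomposable subspace. Thus Casazza's examples exist as a by-product.

In (2) one cannot ask for coarse embeddings (Proposition \ref{sharp}). If we do not insist on all subspaces, coarse embeddings are possible, and the weak Hilbert condition can be made much stronger.

\begin{thm}\label{B}
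Let $(G_i)$ be finite connected graphs of bounded degree and strictly increasing size, with $\operatorname{girth}(G_i)/\log\log|G_i|\to\infty$. There is a separable Banach space $X$ with the following properties.
\begin{enumerate}
\item For every $\e>0$ and all large $n$, each $n$-dimensional subspace of $X$ has a $(1+\e)$-Euclidean, $(1+\e)$-complemented subspace of codimension at most $n^\e$.
\item There are $L_i\to\infty$ and $f_i:G_i\to X$ such that
\[
\tfrac12\min\{\rho(u,v),L_i\}^{1/2}\le\|f_i(u)-f_i(v)\|\le2\min\{\rho(u,v),L_i\}^{1/2}.
\]
\end{enumerate}
In particular $X$ is a weak Hilbert space into which $(G_i)$ embeds coarsely.
\end{thm}

This applies to expanders of logarithmic girth, and for them $n^\e$ cannot be replaced by a power of $\log n$ (Proposition \ref{sharp}). Since such expanders violate the coarse Baum--Connes conjecture \cite{WY}, G. Yu's theorem \cite{Yu} on subsets of Hilbert space does not extend to weak Hilbert spaces.

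The closest earlier result known to us is due to Cheng and Wang \cite{CW}. Working with expanders of large girth, they found a superreflexive space whose unit sphere does not embed uniformly into Hilbert space. Theorem \ref{A} gives this behavior in the much smaller class of weak Hilbert spaces, and in all subspaces at once. A linear precedent for the hereditary statement is P. Habala's space \cite{Ha}, all of whose subspaces fail the Gordon--Lewis property.

The space of \cite{ABR} is shown to be weak Hilbert through $\ell_2$ estimates on disjointly supported vectors. That criterion is not available to us. We use instead an inequality for scalar matrices acting on tuples of vectors (Lemma \ref{crit}).

\section{Description of $\X$}

Let $c_{00}$ be the space of finitely supported real sequences. For an interval $E\subset\N$ we write $Ex$ for the restriction of $x$ to $E$. We work with squares of norms. The norm of $\X$ is $\|x\|=Q_1(x)^{1/2}$, where $(Q_M)_{M\ge1}$ is an increasing sequence satisfying the implicit equations
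\begin{align*}
Q_M(x)&=\sup\Big\{\sum_{i\in D}x(i)^2+\sum_{a\in B}\Phi_{a,M}(x):\ |D|,|B|\le M\Big\},\\
R_{a,M}(x)&=\frac1{m_a}\sup_{\E}\sum_{E\in\E}Q_{M^2\min E}(Ex),\\
\Phi_{a,M}(x)&=R_{a,M}(x)\qquad(a\text{ even}),\\
\Phi_{j,M}(x)&=\frac1{m_j}\sup_{(U,B)}\Big(\sum_{e\in U}\|A_ex\|^2+\sum_{b\in B}R_{b,M}(x)\Big)\qquad(j\text{ odd}).
\end{align*}
Here $\E$ is a family of disjoint intervals whose minima form a union of $M$ Schreier sets, and $U$ is a union of $M$ special paths. The exact definitions are in Section \ref{def}. The use of a coding function and of rapidly increasing sequences goes back to \cite{MR,GM}, and the mixed Tsirelson setting is that of \cite{ADKM,ABR}. Two features are different.

The first is the multiplicity $M$. The choices that nearly attain the norms of $d$ different vectors can be merged into a single choice of larger multiplicity. On vectors supported far enough out, a larger multiplicity costs only a constant. This is why $\X$ is weak Hilbert. It replaces the arbitrary disjoint sets of the modified Tsirelson norms, which force unconditionality.

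The second is that the special operations are vector valued. Each $A_e$ maps $c_{00}$ into a finite dimensional space $Z_{j,a}$. For fixed $j$ these spaces are uniformly isomorphic to Euclidean spaces, and as $a$ grows they are $2$-Euclidean on larger and larger subspaces. Yet each contains an image of an expander graph in which edges are about $\sqrt j$ times shorter than typical distances. In every block subspace we find exact vectors on which the norm reproduces an $\ell_2$-average of the norms of the $Z_{j,a}$, up to a small error.

The spaces $Z_{j,a}$ are built in Section \ref{last}. We put compatible Euclidean structures on the small subsets of a graph of large girth. We then compress them at several dimension scales and join the scales along a conditional basis of Hilbert space. Theorem \ref{B} comes directly from this step.

We mention two questions that our method does not settle.

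\begin{prob}
Can the space in Theorem \ref{A} be taken to have type $2$, or to have cotype $2$?
\end{prob}

\begin{prob}
Is there a finitely generated group that embeds coarsely into a weak Hilbert space but not into a Hilbert space?
\end{prob}

\section{Schreier families, averages and Euclidean subspaces}

Let $\Sch_1=\{F\subset\N:|F|\le\min F\}$. Let $\Sch_{n+1}$ consist of the unions of successive sets $F_1<\dots<F_d$ in $\Sch_n$ whose minima form a set in $\Sch_1$. These families increase with $n$, and they are hereditary and spreading. A family of disjoint intervals is \emph{$\Sch_n$-admissible} if its minima form a set in $\Sch_n$. We use the following facts.
\begin{itemize}
\item[(S1)] If $\E$ is $\Sch_n$-admissible, and $W_E\subset E$ belongs to $\Sch_l$ for each $E\in\E$, then $\bigcup_EW_E\in\Sch_{n+l}$.
\item[(S2)] A union of at most $p^l$ members of $\Sch_n$, all contained in $[p,\infty)$, belongs to $\Sch_{n+l}$. A subset of $[p,\infty)$ with at most $p^l$ elements belongs to $\Sch_l$.
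\end{itemize}
The second follows from the equality of the Schreier families and their modified versions \cite{ADKM}.

\begin{defn}
Let $a_1<a_2<\cdots$ be integers and put $I_k=[a_k,a_{k+1})$. A finitely supported probability vector $\mu=(\mu_k)$ is an \emph{$(n,\e)$-average} if
\[
\sum\{\mu_k:I_k\cap W\ne\emptyset\}\le\e\qquad\text{for all }W\in\Sch_{2n+1}.
\]
\end{defn}

Convex combinations of $(n,\e)$-averages are again $(n,\e)$-averages.

\begin{lem}\label{ave}
If $a_{k_0}\ge6/\e$, there is a rational $(n,\e)$-average $\mu$ whose support is an interval starting at $k_0$, with $\{a_k:\mu_k>0\}\in\Sch_{2n+2}$.
\end{lem}

\begin{proof}
Take the repeated average of order $2n+2$ on $\{a_k:k\ge k_0\}$ \cite{AMT,AT}. It is rational, is supported on an initial segment lying in $\Sch_{2n+2}$, and gives mass less than $3/a_{k_0}$ to every set in $\Sch_{2n+1}$. The $a_k$ for which $I_k$ meets $W$ form, after the first one is removed, a spread of a subset of $W$. So their mass is at most $6/a_{k_0}$.
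\end{proof}

For an operator $P$ on a normed space $X$, let $h_d(P)$ be the least $C$ such that
\[
\sum_{i=1}^d\Big\|\sum_{k=1}^dT_{ik}Px_k\Big\|^2\le C^2\sum_{k=1}^d\|x_k\|^2
\]
for all $x_k\in X$ and all matrices $T$ that are contractions on $\ell_2^d$. This is nondecreasing in $d$. We write $h_d(X)$ when $P$ is the identity. The next lemma is a finite form of the classical criterion for factoring through Hilbert space \cite{LP}.

\begin{lem}\label{crit}
Let $P$ be a projection on $X$ with $h_{(n+1)^4}(P)\le C$. Then every subspace $F$ of $P(X)$ with $\dim F\le n$ is $C$-Euclidean and $C$-complemented in $X$.
\end{lem}

\begin{proof}
Order the symmetric tensors in $X\otimes X$ as quadratic forms on $X^*$. We claim that for finitely many $x_i\in F$ and $y_k\in X$,
\[
\sum_i x_i\otimes x_i\le\sum_k y_k\otimes y_k\quad\Longrightarrow\quad\sum_i\|x_i\|^2\le C^2\sum_k\|y_k\|^2 .
\]
Apply Carath\'eodory's theorem to the pairs $(x_i\otimes x_i,\|x_i\|^2)$. It allows us to assume that there are $s\le n(n+1)/2+1$ vectors $x_i$. We also assume $y_k\neq0$. The hypothesis gives a contraction $T$, with columns $t_k\in\R^s$, such that $(x_i)_i=\sum_kt_k\otimes y_k=\sum_kt_k\otimes Py_k$.

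Consider the polytope of all $\alpha=(\alpha_k)\ge0$ with
\[
\sum\alpha_kt_kt_k^*=TT^*,\qquad\sum\alpha_k\|y_k\|^2=\sum\|y_k\|^2 .
\]
A vertex $\alpha$ has at most $s(s+1)/2+1\le(n+1)^4$ nonzero coordinates, and the matrix with columns $\sqrt{\alpha_k}\,t_k$ is a contraction. So $\sum\alpha_kt_k\otimes Py_k$ has norm at most $C(\sum\|y_k\|^2)^{1/2}$ in $\ell_2^s(X)$. Since $(1,\dots,1)$ is a convex combination of vertices, the claim follows.

By the claim,
\[
\pi(u)=\inf\Big\{C^2\sum\|y_k\|^2-\sum\|x_i\|^2:\ x_i\in F,\ u+\sum x_i\otimes x_i\le\sum y_k\otimes y_k\Big\}
\]
is a real valued sublinear functional. Choose a linear $\phi\le\pi$. The quadratic form $y\mapsto\phi(y\otimes y)$ is nonnegative, at most $C^2\|y\|^2$ on $X$, and at least $\|y\|^2$ on $F$. Hence $F$ is $C$-Euclidean, and the orthogonal projection onto $F$ for this form has norm at most $C$.
\end{proof}

Both of our spaces are assembled from the following finite dimensional pieces. Here $G$ need not be connected, and $\rho=\infty$ between components. The \emph{corank} of a projection is the dimension of its kernel.

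\begin{prop}\label{block}
For all $\Delta\ge3$, $L\ge1$, $p\in\N$ and $0<\e\le1$ there is $K$ with the following property. Let $n\ge K$ be an integer. Let $G$ be a finite graph with degrees at most $\Delta$, girth at least $K\log n$, and $|G|^2\le e^n$. Then there are a finite dimensional $K$-Euclidean space $Z$ and a map $f:G\to Z$ such that:
\begin{enumerate}
\item $\frac12\min\{\rho(u,v),L\}^{1/2}\le\|f(u)-f(v)\|\le2\min\{\rho(u,v),L\}^{1/2}$.
\item For every real $N\ge1$ there is a projection $P$ on $Z$, of corank at most $N$, with $h_d(P)\le1+\e$ for all $d\le\max\{N,n\}^p$. If $N<n$, then $P$ is the identity.
\end{enumerate}
\end{prop}

The proof is independent of the next four sections and is given in Section \ref{last}.

\section{The definition of $\X$ and its basic properties}\label{def}

Let $\Lambda_i$ be the Cayley graph of $SL_2(\Z/3^i\Z)$ with respect to $\left(\begin{smallmatrix}1&\pm2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\\pm2&1\end{smallmatrix}\right)$. In $SL_2(\Z)$ these matrices generate a free subgroup of finite index, which maps onto each of the finite groups. By Selberg's theorem, $(\Lambda_i)$ is an expander \cite[Chapter 4]{Lu}. A word of length $w$ has entries of modulus at most $3^w$, so $\Lambda_i$ has girth at least $i$. Also $|\Lambda_i|^2\le e^{9i}$. For $i'\le i$ the reduction $\Lambda_i\to\Lambda_{i'}$ is $1$-Lipschitz and has fibres of equal size.

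For odd $j$, let $K_j$ be the constant of Proposition \ref{block} for $\Delta=4$, $L=j$, $p=8$, $\e=1$. For even $j$ put $K_j=1$. Given odd $j$ and even $a>j$, apply the proposition with $G=\Lambda_i$ and $n=9i$, where $i=i(j,a)\ge a$ is large enough. After rescaling the map, we get a normed space $Z_{j,a}$ and $f_{j,a}:\Lambda_{i(j,a)}\to Z_{j,a}$. We choose coordinates on $Z_{j,a}$, with Euclidean norm $|\cdot|$, so that
\begin{gather}
\|z\|\le|z|\le K_j\|z\|,\qquad h_{a^8}(Z_{j,a})\le2,\label{Z}\\
\frac{\min\{\rho(u,v),j\}}{16j}\le\|f_{j,a}(u)-f_{j,a}(v)\|^2\le\frac{\min\{\rho(u,v),j\}}{j}.\label{f}
\end{gather}

Next choose integers $4\le m_1<m_2<\cdots$ growing so fast that $\sum_a1/m_a\le1/2$ and
\begin{equation}\label{tau}
m_a\tau_a\le2^{-a}K_a^{-2},\qquad\text{where }\tau_a=\sum_{b>a}\frac b{m_b}.
\end{equation}
Finally put $n_0=1$ and, for $a\ge1$,
\[
\nu_a=2n_{a-1}+3,\qquad\ell_a=3^{m_{a+1}}\nu_a,\qquad n_a=2\ell_a+3 .
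\]

\begin{defn}
A \emph{link of type $j$} ($j$ odd) is a tuple $e=(j,a,q,A_e)$. Here $a>j$ is even, $q\ge a$ is an integer, and $A_e:c_{00}\to Z_{j,a}$ is a linear map whose matrix has algebraic entries and vanishes outside the columns in $[a,q]$.

There are countably many links. Fix an injection $\sigma$ from the set of links into the even integers, with $\sigma(e)>q$. We call $a(e)=a$ the \emph{source} of $e$ and $\sigma(e)$ its \emph{target}, and we put $J_e=[a(e),\sigma(e))$.

A \emph{chain} is a sequence of links of one type in which the target of each link is the source of the next. A finite chain of type $j$ is a \emph{special path} if its sources form a set in $\Sch_{n_j}$.
\end{defn}

\begin{lem}[Tree-like property]\label{tree}
Let $\beta,\beta'$ be chains, and suppose the first source of $\beta'$ is at most the first source of $\beta$. If $e\in\beta$ has the same source as some link of $\beta'$, then all links of $\beta$ that precede $e$ belong to $\beta'$.
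\end{lem}

\begin{proof}
If $e$ is not first in $\beta$, both chains contain a link with target $a(e)$. These two links coincide because $\sigma$ is injective. Repeat the argument with this link.
\end{proof}

\begin{defn}
We define functions $Q^t_M$ on $c_{00}$, for $t\ge0$ and $M\in\N$, starting from $Q^0_M=0$. Suppose that all $Q^t_M$ are known.
\begin{enumerate}
\item For every $a\in\N$ put
\[
R^t_{a,M}(x)=\frac1{m_a}\sup_\E\sum_{E\in\E}Q^t_{M^2\min E}(Ex).
\]
Here $\E$ runs over the finite families of disjoint finite intervals whose minima form a union of at most $M$ sets in $\Sch_{n_a}$.
\item Let $\A^t$ be the set of links $e$ such that $\|A_ex\|^2\le R^t_{a(e),1}(x)$ for all $x$.
\item A \emph{$(j,M)$-pair} is a pair $(U,B)$ of the following kind. The set $U\subset\A^t$ is a union of at most $M$ special paths of type $j$, and its links have pairwise distinct sources. The set $B$ consists of at most $M$ even integers greater than $j$, none of them the source of a link in $U$.
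\item For even $a$ put $\Phi^t_{a,M}=R^t_{a,M}$. For odd $j$ put
\[
\Phi^t_{j,M}(x)=\frac1{m_j}\sup\Big\{\sum_{e\in U}\|A_ex\|^2+\sum_{b\in B}R^t_{b,M}(x):\ (U,B)\text{ a $(j,M)$-pair}\Big\}.
\]
\item Put $Q^{t+1}_M(x)=\sup\big\{\sum_{i\in D}x(i)^2+\sum_{a\in B}\Phi^t_{a,M}(x):D,B\subset\N,\ |D|,|B|\le M\big\}$.
\end{enumerate}
\end{defn}

All these functions are squares of seminorms, and they increase with $t$ and with $M$. By induction $Q^t_M(x)\le2\|x\|_2^2$ and $R^t_{a,M}(x),\Phi^t_{a,M}(x)\le2\|x\|_2^2/m_a$. We drop the superscript for the limits as $t\to\infty$. The limits satisfy the same equations, with links taken from $\A=\bigcup_t\A^t$. The space $\X$ is the completion of $c_{00}$ in the norm $\|x\|=Q_1(x)^{1/2}$.

Directly from the equations,
\begin{gather}
\sum_{E\in\E}Q_1(Ex)\le m_aQ_1(x)\qquad(a\text{ even, }\E\ \Sch_{n_a}\text{-admissible}),\label{low}\\
Q_{Mp}(x)\le m_2Q_M(x),\qquad Q_{p^n}(x)\le m_2^nQ_1(x)\qquad(\supp x\subset[p,\infty)).\label{mult}
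\end{gather}
By \eqref{low}, the interval projections have norm at most $m_2^{1/2}$. So the unit vectors form a Schauder basis of $\X$.

\begin{lem}[Splitting]\label{split}
Let $\F$ be a finite family of disjoint intervals covering $\supp x$. If $\Omega_M$ is one of $Q^t_M$, $R^t_{a,M}$, $\Phi^t_{a,M}$, or one of their limits, then
\[
\Omega_M(x)\le\sum_{F\in\F}\Omega_{3M}(Fx).
\]
\end{lem}

\begin{proof}
We use induction on $t$, so assume the statement for $Q^t$. For $\E$ as in the definition of $R^t_{a,M}$ and $E\in\E$,
\[
Q^t_{M^2\min E}(Ex)\le\sum_{F\cap E\ne\emptyset}Q^t_{(3M)^2\min(E\cap F)}\big((E\cap F)x\big).
\]
For fixed $F$, the minima of the intervals $E\cap F$ form a union of $M+1$ sets in $\Sch_{n_a}$. This gives the statement for $R^t$.

Let $(U,B)$ be a $(j,M)$-pair. For $F\in\F$, let $U_F$ be the set of $e\in U$ with $J_e\subset F$. Let $B_F$ consist of $B$ and the sources of those $e\in U\setminus U_F$ for which $J_e$ meets $F$. Each path contributes at most two such links, so $(U_F,B_F)$ is a $(j,3M)$-pair. If $e\in U_F$, then $A_ex=A_eFx$. If $e$ is in no $U_F$, let $x'$ be the sum of the $Fx$ with $F\cap J_e\neq\emptyset$. Then
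\[
\|A_ex\|^2=\|A_ex'\|^2\le R^t_{a(e),1}(x')\le\sum_{F\cap J_e\ne\emptyset}R^t_{a(e),3}(Fx).
\]
Adding these estimates and those for $b\in B$ gives the statement for $\Phi^t$, and hence for $Q^{t+1}$.
\end{proof}

\begin{lem}\label{env}
$\Phi_{a,M}\le R_{a,3M}$ for all $a$ and $M$.
\end{lem}

\begin{proof}
Only odd $a=j$ needs proof. Given $x$ and a $(j,M)$-pair $(U,B)$, cut a long initial interval of $\N$ at all sources and targets of $U$. By spreading, the minima of the resulting intervals $F$ form a union of $2M+1$ sets in $\Sch_{n_j}$. By Lemma \ref{split},
\[
\|A_ex\|^2\le\sum_{F\subset J_e}R_{a(e),3}(Fx),\qquad R_{b,M}(x)\le\sum_FR_{b,3M}(Fx).
\]
For each $F$, at most $2M$ indices occur on the right, and they are even and distinct. So the sum associated with $(U,B)$ is at most $\sum_FQ_{3M}(Fx)\le m_jR_{j,3M}(x)$.
\end{proof}

\begin{prop}\label{merge}
Let $d\le p^8$, and let $x_1,\dots,x_d$ be supported in $[p,\infty)$. Let $y_i=\sum_kT_{ik}x_k$, where $T$ is a contraction on $\ell_2^d$. If $\Omega_M$ is one of $Q^t_M$, $R^t_{a,M}$, $\Phi^t_{a,M}$, then
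\[
\sum_{i=1}^d\Omega_M(y_i)\le4\sum_{i=1}^d\Omega_{3dM}(x_i).
\]
\end{prop}

\begin{proof}
Again assume the statement for $Q^t$.

\emph{The functions $R^t$.} For each $i$ let $\E_i$ be a family allowed in $R^t_{a,M}$. Cut the union of all these intervals at all points $\min E$ and $\max E+1$. We get a family $\F$ whose minima form a union of $2dM$ sets in $\Sch_{n_a}$. By Lemma \ref{split} and the inductive hypothesis,
\begin{align*}
\sum_i\sum_{E\in\E_i}Q^t_{M^2\min E}(Ey_i)&\le\sum_{F\in\F}\sum_iQ^t_{3M^2\min F}(Fy_i)\\
&\le4\sum_i\sum_{F\in\F}Q^t_{9dM^2\min F}(Fx_i).
\end{align*}
As $9dM^2\le(3dM)^2$, the last sum is at most $4m_a\sum_iR^t_{a,3dM}(x_i)$.

\emph{The functions $\Phi^t_j$, $j$ odd.} For each $i$ let $(U_i,B_i)$ be a $(j,M)$-pair. Discard the links with target at most $p$, since they vanish on our vectors. Then $U=\bigcup_iU_i$ is a union of at most $dM$ special paths. List these in order of first source, and remove from each path the links that occur in earlier ones. By Lemma \ref{tree} we are left with final segments, which partition $U$.

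Call the first link of each nonempty segment \emph{initial}. By Lemma \ref{tree} again, a noninitial link does not share its source with a link of an earlier path. So the noninitial links have pairwise distinct sources. Their sources exceed $p$, being targets of links that were not discarded.

Let $B$ consist of all the $B_i$ together with the sources of the initial links, so that $|B|\le2dM$. Let $U'=\{e\in U:a(e)\notin B\}$. It is obtained by deleting the initial links and at most $|B|$ others, so it is a union of at most $3dM$ special paths. Thus $(U',B)$ is a $(j,3dM)$-pair.

The links of $U_i\setminus U'$ have distinct sources, which lie in $B\setminus B_i$. Since they belong to $\A^t$,
\[
\sum_{e\in U_i}\|A_ey_i\|^2+\sum_{b\in B_i}R^t_{b,M}(y_i)\le\sum_{e\in U'}\|A_ey_i\|^2+\sum_{b\in B}R^t_{b,M}(y_i).
\]
Now sum over $i$. For $e\in U'$ we have $d\le a(e)^8$, so \eqref{Z} gives $\sum_i\|A_ey_i\|^2\le4\sum_i\|A_ex_i\|^2$. For $b\in B$ use the statement for $R^t$. This proves the statement for $\Phi^t$.

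\emph{The functions $Q^{t+1}$.} Take the unions of the $d$ sets $D$ and of the $d$ sets $B$. Then apply the inequality to each term, using that $T$ is a contraction for the coordinate terms.
\end{proof}

\begin{prop}\label{wh}
$\X$ is a weak Hilbert space.
\end{prop}

\begin{proof}
Let $P_p$ be the projection onto the coordinates in $[p,\infty)$, where $p\ge2$. Since $3p^8\le p^{10}$, Proposition \ref{merge}, \eqref{mult} and \eqref{low} give $h_{p^8}(P_p)^2\le4m_2^{11}$. If $\dim E=n\ge2$, take $p=\lceil n/2\rceil+1$. Then $(n+1)^4\le p^8$ and $\dim(E\cap P_p\X)\ge n/3$. Apply Lemma \ref{crit}.
\end{proof}

\section{Rapidly increasing sequences and exact links}

In this section and the next, all vectors and intervals lie in $[3,\infty)$, and we write $p_E=\min E$. Put
\begin{align*}
\Psi_n(x)&=\sup\sum_{E\in\E}Q_{p_E^n}(Ex),\qquad
\Theta_{a,n}(x)=\sup\sum_{E\in\E}\Phi_{a,p_E^n}(Ex),\\
H_{a,n}(x)&=\sup\sum_{E\in\E}\Big(\sum_{i\in D_E}x(i)^2+\sum_{b\in B_E}\Phi_{b,p_E^n}(Ex)\Big).
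\end{align*}
The suprema are over $\Sch_n$-admissible families $\E$, and over sets $D_E\subset E$ and $B_E\subset(a,\infty)$ with at most $p_E^n$ elements. These quantities increase with $n$, and $Q_1,\Theta_{a,n},H_{a,n}\le\Psi_n$. Shrinking the intervals shows that $\Psi_n(Jx)\le\Psi_n(x)$ for every interval $J$.

\begin{lem}\label{psi}
The following hold.
\begin{enumerate}
\item $\Psi_n\le m_2^{2n}Q_1$.
\item If $\E$ is $\Sch_n$-admissible, then $\sum_{E\in\E}R_{b,p_E^{n+1}}(Ex)\le m_b^{-1}\Psi_{n_b+2n+3}(x)$.
\item $\Psi_{\nu_a}\le\tau_a\Psi_{\ell_a}+2\Theta_{a,\ell_a}+2H_{a,\ell_a}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), use \eqref{mult} on each interval and then apply \eqref{low}, with $a=2$, $n$ times.

For (2), we may assume that the intervals $E'$ used to compute $R_{b,p_E^{n+1}}(Ex)$ lie in $E$. By (S2) and (S1), all of them together form an $\Sch_{n_b+2n+1}$-admissible family. Their multiplicities are $p_E^{2n+2}p_{E'}\le p_{E'}^{2n+3}$.

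For (3), expand each $Q_{p_E^n}(Ex)$ by its equation, and separate the indices $b<a$, $b=a$ and $b>a$. By Lemma \ref{env} and (2), the indices $b<a$ contribute at most $\sum_{b<a}m_b^{-1}\Psi_{n_b+2n+3}(x)$. So for $n\ge\nu_a$,
\[
\Psi_n\le\tfrac12\Psi_{3n}+\Theta_{a,n}+H_{a,n}.
\]
Iterate this $m_{a+1}$ times from $n=\nu_a$, and note that $2^{-m_{a+1}}\le\tau_a$.
\end{proof}

We now describe how averages are estimated. Let $\supp x_k\subset I_k=[a_k,a_{k+1})$ and $Q_{3a_k^n}(x_k)\le C$. Let $\mu$ be an $(n,\e)$-average, and let $x=\sum c_kx_k$ with $c_k^2=\mu_k$.

Suppose we are given an $\Sch_n$-admissible family $\E$ and, for each $E\in\E$, at most $2p_E^n$ \emph{marked} points of $E$. Let $W$ consist of the marked points and the endpoints of the intervals. Since $2p_E^n+2\le p_E^{n+1}$, (S2) and (S1) give $W\in\Sch_{2n+1}$. Call $k$ \emph{good} if $I_k\cap W=\emptyset$, and let $x'$ be the sum of the good terms of $x$. If $k$ is good, then $I_k$ is contained in, or disjoint from, each $E\in\E$.

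By Lemma \ref{split}, $Q_1(x-x')\le C\e$. So if $\Omega\le\Psi_n$ is the square of a seminorm, Lemma \ref{psi}(1) gives
\begin{equation}\label{good}
\Omega(x)\le2\Omega(x')+2m_2^{2n}C\e .
\end{equation}
Take no marked points and $\Omega(y)=\sum_EQ_{p_E^n}(Ey)$. If $I_k\subset E$, then $p_E\le a_k$, so Lemma \ref{split} gives $\Omega(x')\le C$. Therefore
\begin{equation}\label{3C}
\Psi_n(x)\le3C\qquad\text{if }\e\le\tfrac12m_2^{-2n}.
\end{equation}

\begin{lem}\label{james}
For every $n$, every block subspace of $\X$ contains $x\in c_{00}$ with $\|x\|=1$ and $\Psi_n(x)\le6m_2$.
\end{lem}

\begin{proof}
Suppose this fails in $Y$, and let $(x_k)$ be a normalized block sequence in $Y$. Pass to a subsequence and choose $(a_k)$ so that $\supp x_k\subset[3a_k^n,a_{k+1})$. By \eqref{mult}, $Q_{3a_k^n}(x_k)\le m_2$. Lemma \ref{ave} and \eqref{3C} give successive vectors $x=\sum c_kx_k$ with $\sum c_k^2=1$ and $\Psi_n(x)\le3m_2$, each involving an $\Sch_{2n+2}$-admissible family of terms. By our assumption, $Q_1(x)<1/2$ for each of them.

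Normalize these vectors and repeat, $t$ times in all. We reach a unit vector $\sum c_kx_k$ with $\sum c_k^2>2^t$, whose terms form an $\Sch_{t(2n+2)}$-admissible family. Take $t=m_a$, with $a$ even and so large that $m_a(2n+2)\le n_a$. Then \eqref{low} gives $2^{m_a}<m_a$, which is absurd.
\end{proof}

\begin{defn}
A sequence $(x_k)$ is a \emph{$C$-rapidly increasing sequence} ($C$-RIS) relative to $(a_k)$ if $\supp x_k\subset I_k$ and $\Psi_{\nu_{a_k}}(x_k)\le C$ for all $k$. Zero terms are allowed.
\end{defn}

By Lemma \ref{james}, every block subspace contains a normalized $6m_2$-RIS, with $a_1$ as large as we please.

Let $(x_k)$ be a $C$-RIS with $a_1>a$, and put $n=\ell_a$. For $M\le a_k^{n+2}$ and every interval $J$,
\begin{equation}\label{ris}
Q_M(x_k)\le C,\qquad
R_{b,M}(Jx_k)\le\begin{cases}C/m_b&\text{if }b<a_k,\\2Cb/m_b&\text{if }b\ge a_{k+1}.\end{cases}
\end{equation}
Indeed, $n_{a_k-1}\ge n_a=2n+3$, so $\nu_{a_k}\ge n_b+2n+5$ for $b<a_k$. This gives the first estimate and, by Lemma \ref{psi}(2), the second. The third holds because $\|x_k\|_2^2\le Ca_{k+1}$.

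Put $\e_a=\frac12\tau_am_2^{-2\ell_a}$. For $(\ell_a,\e_a)$-averages, the error term in \eqref{good} equals $C\tau_a$.

\begin{lem}\label{risave}
Let $(x_k)$ be a $C$-RIS with $a_1>a$. Let $\mu$ be an $(\ell_a,\e_a)$-average, and let $x=\sum c_kx_k$ with $c_k^2=\mu_k$. Then
\[
H_{a,\ell_a}(x)\le5C\tau_a,\qquad\Psi_{\nu_a}(x)\le2\Theta_{a,\ell_a}(x)+13C\tau_a\le19C/m_a .
\]
\end{lem}

\begin{proof}
Put $n=\ell_a$. Let $\Omega$ be one of the sums defining $H_{a,n}$, and mark the points of $D_E$ and of $B_E\cap E$. The coordinate terms vanish on $x'$. If $k$ is good, $I_k\subset E$ and $b\in B_E$, then $b\notin I_k$. So by Lemmas \ref{env} and \ref{split} and by \eqref{ris},
\[
\Phi_{b,p_E^n}(Ex')\le\sum_{k\text{ good},\,I_k\subset E}\mu_kR_{b,9p_E^n}(x_k)\le\frac{2Cb}{m_b}\sum_{I_k\subset E}\mu_k .
\]
Thus $\Omega(x')\le2C\tau_a$, and \eqref{good} gives $H_{a,n}(x)\le5C\tau_a$.

The same computation with $b=a<a_k$ gives $\Theta_{a,n}(x)\le2C/m_a+C\tau_a\le3C/m_a$. Now use Lemma \ref{psi}(3) and \eqref{3C}.
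\end{proof}

The next result takes the place of the usual exact pairs. Put $C_1=456\,m_2$.

\begin{prop}[Exact links]\label{exact}
Let $Y$ be a block subspace, $j$ odd and $a>j$ even. There are a link $e\in\A$ of type $j$ with source $a$, and a linear map $V:Z_{j,a}\to Y$, such that for all $z$ we have $\supp Vz\subset J_e$ and
\[
A_eVz=z,\qquad\Psi_{\nu_a}(Vz)\le C_1|z|^2,\qquad H_{a,\ell_a}(Vz)\le C_12^{-a}|z|^2 .
\]
\end{prop}

\begin{proof}
Let $d=\dim Z_{j,a}$. Take a normalized $6m_2$-RIS $(x_k)$ in $Y$ with $a_1>\max\{a,d,6/\e_a\}$. By Lemma \ref{ave}, choose successive rational $(\ell_a,\e_a)$-averages $\mu^1,\dots,\mu^d$. By (S2), the intervals $I_k$ that they involve form an $\Sch_{n_a}$-admissible family.

Choose $t\ge1$ so that $Q^t_1(x_k)>1/4$ for these finitely many $k$. By the Hahn--Banach theorem there are rational functionals $\phi_k$, supported in $I_k$, with $\phi_k(x_k)\ge1/2$ and $\phi_k(x)^2\le Q^t_1(I_kx)$ for all $x$. Replace $x_k$ by $x_k/\phi_k(x_k)$, which gives a $24m_2$-RIS. Define
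\[
(Ax)_s=\frac1{\sqrt{m_a}}\sum_k\sqrt{\mu_k^s}\,\phi_k(x),\qquad
Vz=\sqrt{m_a}\sum_{s=1}^dz_s\sum_k\sqrt{\mu_k^s}\,x_k .
\]
Then $AV$ is the identity. By the Cauchy--Schwarz inequality,
\[
\|Ax\|^2\le|Ax|^2\le m_a^{-1}\sum_kQ^t_1(I_kx)\le R^t_{a,1}(x).
\]
So $e=(j,a,q,A)$ belongs to $\A$, where $q$ is the largest point of the intervals involved. If $|z|=1$, then $\sum_sz_s^2\mu^s$ is an $(\ell_a,\e_a)$-average. The two estimates now follow from Lemma \ref{risave} and \eqref{tau}.
\end{proof}

\section{The basic evaluation}

The following proposition reproduces the norms of the spaces $Z_{j,a}$ inside an arbitrary block subspace.

\begin{prop}\label{basic}
Let $Y$ be a block subspace and let $j$ be odd. There are arbitrarily large even integers $a_1<\dots<a_r$, a probability vector $(\mu_l)_{l\le r}$, and a linear map $S:\bigoplus_{l\le r}Z_{j,a_l}\to Y$ with the following property. If $z=(z_l)$ and $\|z_l\|\le1$ for all $l$, then
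\[
\sum_l\mu_l\|z_l\|^2\le\|Sz\|^2\le4\sum_l\mu_l\|z_l\|^2+19\,C_12^{-j}.
\]
\end{prop}

\begin{proof}
Put $n=\ell_j$. Take an even $a_1>\max\{j,6/\e_j\}$ so large that $a^n2^{-a}\le\tau_j$ for all $a\ge a_1$. Use Proposition \ref{exact} repeatedly to choose a link $e_l$ of type $j$ with source $a_l$, together with its map $V_l$, and put $a_{l+1}=\sigma(e_l)$. Thus $I_l=J_{e_l}$.

Let $\mu$ be the $(n,\e_j)$-average given by Lemma \ref{ave}, with support $\{1,\dots,r\}$. Set
\[
y_l=V_lz_l,\qquad x=\sum_{l\le r}\sqrt{\mu_l}\,y_l,\qquad Sz=\sqrt{m_j}\,x .
\]
The links $e_1,\dots,e_r$ form a special path, and $A_{e_l}x=\sqrt{\mu_l}\,z_l$. This gives the lower estimate.

For the upper estimate put $C=C_1K_j^2$. By \eqref{Z}, $(y_l)$ is a $C$-RIS and $H_{a_l,\ell_{a_l}}(y_l)\le C2^{-a_l}$. We shall estimate $\Theta_{j,n}(x)$. Fix an $\Sch_n$-admissible family $\E$ and $(j,p_E^n)$-pairs $(U_E,B_E)$, and let
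\[
\Omega(y)=\frac1{m_j}\sum_{E\in\E}\Big(\sum_{e\in U_E}\|A_eEy\|^2+\sum_{b\in B_E}R_{b,p_E^n}(Ey)\Big).
\]

Call a link \emph{foreign} if it is not one of the $e_l$. If a chain has links with sources $a_l$ and $a_{l'}$, where $l<l'$, then it contains $e_l$, by Lemma \ref{tree}. So each path has at most one foreign link whose source is one of the $a_l$. In each $E$ we mark the points of $B_E$ and the sources of these particular foreign links of $U_E$. This marks at most $2p_E^n$ points of $E$.

Fix $E$, and let $\Gamma_E$ be the set of good $l$ with $I_l\subset E$. There are three kinds of terms in $\Omega(x')$.

\emph{The terms of $B_E$.} As in Lemma \ref{risave}, they add up to at most $2C\tau_j\sum_{l\in\Gamma_E}\mu_l$.

\emph{The links $e_l$.} They contribute at most $\sum_{l\in\Gamma_E}\mu_l\|z_l\|^2$.

\emph{The foreign links.} For such a link $e$, Lemma \ref{split} gives
\[
\|A_eEx'\|^2\le R_{a(e),1}(J_eEx')\le\sum_{l\in\Gamma_E}\mu_lR_{a(e),3}(J_ey_l).
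\]
Fix $l\in\Gamma_E$, and sum $R_{a(e),3}(J_ey_l)$ over the foreign links $e\in U_E$, according to the position of $a(e)$.
\begin{itemize}
\item The links with $a(e)<a_l$ have distinct sources greater than $j$. By \eqref{ris} they give at most $C\tau_j$.
\item None has $a(e)=a_l$, because $l$ is good.
\item Those with $a(e)\ge a_{l+1}$ give zero.
\item Consider the links of one path with $a_l<a(e)<a_{l+1}$. Their intervals $J_e$ form an $\Sch_{n_j}$-admissible family, and $n_j\le\ell_{a_l}$. So they give at most $H_{a_l,\ell_{a_l}}(y_l)\le C2^{-a_l}$. There are at most $p_E^n\le a_l^n$ paths, so the total is at most $C\tau_j$.
\end{itemize}

Summing over $E$, we get $m_j\Omega(x')\le\sum_l\mu_l\|z_l\|^2+4C\tau_j$. By \eqref{good}, and since $m_j\ge4$,
\[
\Theta_{j,n}(x)\le\frac2{m_j}\sum_l\mu_l\|z_l\|^2+3C\tau_j .
\]
Lemma \ref{risave} now gives
\[
\|Sz\|^2\le m_j\Psi_{\nu_j}(x)\le4\sum_l\mu_l\|z_l\|^2+19\,Cm_j\tau_j ,
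\]
and $Cm_j\tau_j\le C_12^{-j}$ by \eqref{tau}.
\end{proof}

\section{Embeddings of expanders}

\begin{proof}[Proof of Theorem \ref{A}]
Part (1) is Proposition \ref{wh}.

For (2) we may assume that $Y$ is a block subspace, since every infinite dimensional subspace contains an isomorphic copy of one. Fix an odd $j$. Apply Proposition \ref{basic} with $a_1$ so large that $|\Lambda_{i(j,a_l)}|\ge2j4^j$ for all $l$. For $i\ge\max_li(j,a_l)$, let $\pi_l:\Lambda_i\to\Lambda_{i(j,a_l)}$ be the reduction, and put
\[
F(u)=S\big((f_{j,a_l}(\pi_lu))_{l\le r}\big),\qquad u\in\Lambda_i .
\]
By \eqref{f}, the proposition applies to $F(u)-F(v)$. For adjacent $u,v$ it gives $\|F(u)-F(v)\|^2\le C_2/j$, where $C_2=4+19C_1$.

Suppose that $\|F(u)-F(v)\|\le1/6$. Then the $l$ with $\rho(\pi_lu,\pi_lv)\ge j$ have total $\mu$-mass at most $16/36$, so those with $\rho(\pi_lu,\pi_lv)<j$ have mass greater than $1/2$. For fixed $u$ and $l$, the latter inequality holds for a proportion at most $1/(2j)$ of the vertices $v$. By Markov's inequality, $\|F(u)-F(v)\|\le1/6$ holds for a proportion at most $1/j$ of the $v$.

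Hence $(j/C_2)^{1/2}F$ is $1$-Lipschitz, and each ball of radius $(j/C_2)^{1/2}/12$ receives at most a proportion $1/j$ of $\Lambda_i$. Letting $j$ tend to infinity slowly with $i$ proves (2).

Say that a space \emph{concentrates} $(\Lambda_i)$ if, for some $R$, every $1$-Lipschitz map of any $\Lambda_i$ into it has average distance at most $R$ from its mean. The expander cannot embed weakly into such a space. N. Ozawa \cite[Theorem A.1]{Oz} proved that a space whose unit ball embeds uniformly into a Hilbert space concentrates every expander. This gives (3).

The unit ball of a separable Banach lattice of finite cotype is uniformly homeomorphic to the unit ball of a Hilbert space; see \cite{OS,Ch} and \cite[Chapter 9]{BL}. A uniform embedding of $Y$ into a lattice of finite cotype maps the unit ball into a bounded subset of a separable sublattice, contradicting (3). A coarse embedding, composed with the maps from (2) and rescaled, gives a weak embedding of $(\Lambda_i)$ into a separable sublattice, contradicting Ozawa's theorem. This proves (4).

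Finally, the spaces in (5) are uniformly curved, and uniformly curved spaces concentrate every expander \cite{Pi3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For $t\ge1$, let $G^{(t)}$ be the disjoint union of the $G_i$ with $2^{t-1}<\log_2|G_i|\le2^t$. The sizes are distinct, so $|G^{(t)}|^2\le e^{n(t)}$, where $n(t)=2^{t+2}$. By hypothesis, $\operatorname{girth}(G^{(t)})/\log n(t)\to\infty$.

We can therefore choose integers $k_t\to\infty$ such that, for all $t\ge t_0$, Proposition \ref{block} applies to $G^{(t)}$ and $n(t)$ with $L=p=k_t$ and $\e=1/k_t$. Let $Z_t$ be the resulting space. Let $X$ be the $\ell_2$-sum of the $Z_t$ and of one more Euclidean space, in which the finitely many remaining graphs are mapped to orthonormal vectors, with $L_i=1$. Then (2) holds. It yields a coarse embedding, because $L_i\to\infty$ and each $G_i$ has finite diameter.

To prove (1), fix $\e$ and choose $t_1\ge t_0$ with $k_t\ge10/\e$ for all $t\ge t_1$. Given a large $n$, put $N=n^{\e/2}$. Let $P$ act on each $Z_t$ with $t\ge t_1$ as the projection of Proposition \ref{block}(2), and as zero on the other summands. That projection is the identity unless $n(t)\le N$. So the corank of $P$ is at most $O(1)+N\log_2N\le n^\e$. Since $(n+1)^4\le N^{10/\e}$, we have $h_{(n+1)^4}(P)\le1+\e$. Intersect the given subspace with $P(X)$ and apply Lemma \ref{crit}.
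\end{proof}

The next result shows the limits of both theorems.

\begin{prop}\label{sharp}
\begin{enumerate}
\item Suppose that, for some $C$ and all large $n$, each $n$-dimensional subspace of $X$ has a $C$-Euclidean, $C$-complemented subspace of codimension at most $(\log n)^C$. Then no expander embeds coarsely into $X$.
\item Every infinite dimensional weak Hilbert space has an infinite dimensional subspace into which no expander embeds coarsely.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the following property of a space. There is $C'$ such that, for large $n$, each subspace $F$ of dimension at most $n$ admits an operator $\Pi$ into the space, of norm at most $C'$ and rank at most $(\log\log n)^{C'}$, with $(I-\Pi)F$ being $C'$-Euclidean.

In (1) this property follows by applying the hypothesis twice. In (2), recall that a weak Hilbert space has finite codimensional subspaces $X_1\supset X_2\supset\cdots$ such that the subspaces of $X_n$ of dimension at most $n$ are uniformly Euclidean \cite[Chapter 14]{Pi2}. Choose a basic sequence with $y_k\in X_{\lceil\exp\exp k\rceil}$. Its closed span has the property, with $\Pi$ a basis projection.

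Now let $f$ be a $1$-Lipschitz map from an $n$-vertex member of an expander into such a space, and let $F$ be the span of its image. By the spectral gap, $(I-\Pi)f$ sends half of the vertices into a ball of bounded radius. The graph has diameter $O(\log n)$, so the image of $\Pi f$ is covered by $n^{o(1)}$ unit balls. Thus $f$ sends $n^{1-o(1)}$ vertices into a set of bounded diameter. As the degree is bounded, this rules out a coarse embedding.
\end{proof}

\section{The proof of Proposition \ref{block}}\label{last}

The proof has two parts, which are connected by the following notion.

\begin{defn}
Let $A$ be a finite subset of a finite dimensional Euclidean space $(\HH,|\cdot|)$. A \emph{$(k,\lambda)$-atlas} on $A$ assigns to each $S\subset A$ with $|S|\le k$ a Euclidean norm $q_S$ on $\spa S$, in such a way that
\[
|v|\le q_S(v)\quad\text{on }\spa S,\qquad q_S\le\lambda q_{S'}\quad\text{on }\spa S\cap\spa S' .
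\]
A vector $b\in\HH$ is \emph{compatible} with the atlas if $|\langle b,v\rangle|\le q_S(v)$ for all $S$ and all $v\in\spa S$.
\end{defn}

\subsection{Atlases on graphs of large girth}

Let $\mathbb T$ be the $\Delta$-regular tree. For a symmetric kernel $\Gamma$ we write $\Gamma[x]=\sum\Gamma(u,v)x(u)x(v)$. We say that $\Gamma$ has \emph{range $R$} if it vanishes whenever $\rho(u,v)>R$. The next lemma is modelled on the uniformly bounded representations of T. Pytlik and R. Szwarc \cite{PS}.

\begin{lem}\label{kernel}
Let $0<z<1$ and $0<\eta\le1/4$. There is a symmetric kernel $\Gamma$ on $\mathbb T$, of some finite range $R$, such that
\[
|\Gamma(u,v)-z^{\rho(u,v)}|\le2\eta,\qquad\Gamma[x]\ge\eta\|x\|_2^2,\qquad\Gamma[x\circ\gamma]\le(1+\eta)\Gamma[x]
\]
for all vertices $u,v$, all finitely supported $x$, and all automorphisms $\gamma$ of $\mathbb T$.
\end{lem}

\begin{proof}
Choose $\alpha\in(0,1)$ so that $s=\sin(\alpha\pi/2)$ satisfies $(1+s)/(1-s)\le1+\eta$. For $0<t<1$ and $|\zeta|\le1$, put
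\[
w(\zeta)=\Big(\frac{1-t\zeta}{1+t\zeta}\Big)^\alpha,\qquad h(\zeta)=\frac{1-w(\zeta)}{1+w(\zeta)} .
\]
The function $h$ is holomorphic near the closed disc and has real Taylor coefficients. Moreover $h(0)=0$, $|h|<1$, and $|\operatorname{Im}w|\le s|w|$. For $t$ close to $1$ there is $\zeta_0\in(0,1)$ with $h(\zeta_0)=z$. For real $\theta$,
\begin{equation}\label{ratio}
\Big|\frac{1-e^{-i\theta}h}{1-e^{i\theta}h}\Big|^2=\Big|\frac{w\cos(\theta/2)+i\sin(\theta/2)}{w\cos(\theta/2)-i\sin(\theta/2)}\Big|^2\le\frac{1+s}{1-s}\le1+\eta .
\end{equation}

Let $V=h(B)$, where $B$ is the backward shift on $\ell_2$. By von Neumann's inequality, $\|V\|<1$. Fix an end $\omega$ of $\mathbb T$, and let $u=u_0,u_1,\dots$ be the ray from $u$ to $\omega$. For $\psi\in\ell_2$, put
\[
\xi^\omega_u=\sum_{k\ge0}e_{u_k}\otimes V^k\psi\in\ell_2(\mathbb T;\ell_2),\qquad\Gamma_\omega(u,v)=\langle\xi^\omega_u,\xi^\omega_v\rangle .
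\]
Suppose first that $\psi$ is the multiple of $(\zeta_0^i)_i$ with $\|\psi\|^2=1-z^2$. Then $V\psi=z\psi$, and so $\Gamma_\omega(u,v)=z^{\rho(u,v)}$. Replace $\psi$ by a close finitely supported vector. As $\|V\|<1$, this changes $\Gamma_\omega$ by at most $\eta$ everywhere. As $h(0)=0$, a power of $V$ now annihilates $\psi$, so $\Gamma_\omega$ has finite range.

Let $\omega'$ be another end. Index the line from $\omega'$ to $\omega$ by $\Z$. The functions $F=\sum x(u)\xi_u^\omega$ and $F'=\sum x(u)\xi_u^{\omega'}$ agree off this line. On the line,
\[
F(i)=\sum_{k\ge0}V^kY(i-k),\qquad F'(i)=\sum_{k\ge0}V^kY(i+k).
\]
Here $Y(i)$ is the sum of $x(u)V^{\rho(u,i)}\psi$ over the vertices $u$ whose nearest point on the line is $i$. Taking Fourier series along the line gives
\[
\widehat F(\theta)=(1-e^{i\theta}V)^{-1}(1-e^{-i\theta}V)\widehat{F'}(\theta).
\]
By \eqref{ratio}, von Neumann's inequality and Parseval's identity, $\Gamma_\omega[x]\le(1+\eta)\Gamma_{\omega'}[x]$. An automorphism of $\mathbb T$ merely changes the end. So we may take $\Gamma$ to be $\Gamma_\omega$ plus $\eta$ times the identity kernel.
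\end{proof}

Small subsets of suitable graphs of large girth are known to behave much better than the whole graph; see for instance \cite{CMM}. We need the following form of this principle.

\begin{prop}\label{atlas}
Let $\Delta\ge3$ and $z,\delta\in(0,1)$. There are $D\ge1$ and $c,g_0>0$ with the following property. Let $G$ be a finite graph with degrees at most $\Delta$ and girth at least $g\ge g_0$. Then there are a Euclidean space with a basis $(e_u)_{u\in G}$, an $(e^{cg},1+\delta)$-atlas on this basis, and compatible vectors $b_{u,v}$ $(u\ne v)$ of norm at most $D$, such that
\[
q_{\{e_u,e_v\}}(e_u-e_v)\le(1+\delta)\kappa,\qquad\langle b_{u,v},e_u-e_v\rangle\ge(1-\delta)\kappa,
\]
where $\kappa=(2-2z^{\rho(u,v)})^{1/2}$.
\end{prop}

\begin{proof}
Let $\eta$ be small in terms of $z$ and $\delta$. Take $\Gamma$ and $R$ from Lemma \ref{kernel}, and choose $\tau>0$ with $\tau^2\Delta^{R+1}\le\eta^2$.

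Call a symmetric kernel $K$ on a subset of $G$ \emph{regular} if it has range $R$, $|K|\le2$, and $K[x]\ge\eta\|x\|_2^2$. Call a map $\chi=(\chi_i)$ from that subset into a Euclidean unit sphere \emph{slow} if $\|\chi(u)-\chi(v)\|\le\tau$ whenever $\rho(u,v)\le R$. In that case
\begin{equation}\label{ims}
\Big|\sum_iK[\chi_ix]-K[x]\Big|\le\eta K[x].
\end{equation}
Indeed, the difference is given by the kernel $K(u,v)(\langle\chi(u),\chi(v)\rangle-1)$. Its entries have modulus at most $\tau^2$, and at most $\Delta^{R+1}$ of them are nonzero in each row.

\emph{The norms.} The ball of radius $g/5$ about a vertex $w$ embeds isometrically into $\mathbb T$. Pulling back $\Gamma$ gives a regular kernel $\Gamma_w$ on this ball. Isometries between finite subsets of $\mathbb T$ extend to automorphisms. Hence $\Gamma_w[x]\le(1+\eta)\Gamma_{w'}[x]$ when $x$ is supported in both balls.

Choose $\beta>0$ with $6(e^{\beta R}-1)\le\tau$, and put $c=2\beta/5$. For $S\subset G$ with $|S|\le e^{cg}$ and $u,w\in S$, let
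\[
\phi_w(u)=\big(e^{-\beta\rho(u,w)}-e^{-\beta g/5}\big)_+,\qquad\chi^S(u)=\phi(u)/\|\phi(u)\|,
\]
where $\phi(u)=(\phi_w(u))_{w\in S}$. For large $g$ we have $\|\phi(u)\|\ge\phi_u(u)\ge1/2$. If $\rho(u,v)\le R$, then
\[
\|\phi(u)-\phi(v)\|\le(e^{\beta R}-1)\big(\|\phi(u)\|+|S|^{1/2}e^{-\beta g/5}\big)\le3(e^{\beta R}-1)\|\phi(u)\| .
\]
So $\chi^S$ is slow. Define a kernel on $S$ by
\[
K_S[x]=\sum_{w\in S}\Gamma_w[\chi^S_wx].
\]
It is regular, and $|K_S(u,v)-z^{\rho(u,v)}|\le3\eta$. For $\rho(u,v)>R$ this holds because $z^{R+1}\le2\eta$.

If $x$ is supported in $S\cap S'$, two applications of \eqref{ims} give
\[
K_S[x]\le\frac1{1-\eta}\sum_{w,w'}\Gamma_w[\chi^S_w\chi^{S'}_{w'}x]\le\frac{1+\eta}{1-\eta}\sum_{w,w'}\Gamma_{w'}[\chi^S_w\chi^{S'}_{w'}x]\le\lambda^2K_{S'}[x],
\]
where $\lambda^2=(1+\eta)^2/(1-\eta)$. Thus the norms $q_S(x)=K_S[x]^{1/2}$ form an $(e^{cg},\lambda)$-atlas on the unit vectors of $\R^G$, for the Euclidean norm $|x|=\sqrt\eta\,\|x\|_2$.

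\emph{The compatible vectors.} Fix $u\ne v$ and put $y=e_u-e_v$. Let $\ell\ge\pi R/(2\tau)$ be a fixed integer, and let $W$ be the $(R+\ell)$-neighbourhood of $\{u,v\}$. For large $g$ we have $|W|\le e^{cg}$. Let $b(x)$ be the $K_W$-inner product of $x|_W$ with $y/q_W(y)$. This functional has norm at most $(2\Delta^{R+1}/\eta)^{1/2}$ with respect to $|\cdot|$, and it depends only on the coordinates within distance $R$ of $\{u,v\}$.

Put $\theta(w)=\frac\pi2\min\{1,(\rho(w,\{u,v\})-R)_+/\ell\}$. The map $(\cos\theta,\sin\theta)$ is slow. The function $\cos\theta$ vanishes off $W$ and equals $1$ on the support of $b$. So for $x$ supported in $S$, \eqref{ims} gives
\[
|b(x)|=|b(x\cos\theta)|\le q_W(x\cos\theta)\le\lambda q_S(x\cos\theta)\le\lambda(1+\eta)^{1/2}q_S(x).
\]
Let $b_{u,v}$ be the vector representing $b/(\lambda(1+\eta)^{1/2})$. It is compatible.

Finally $b(y)=q_W(y)$, and both $q_W(y)^2$ and $q_{\{u,v\}}(y)^2$ are within $12\eta$ of $\kappa^2\ge2-2z$. The required inequalities follow when $\eta$ is small enough.
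\end{proof}

\subsection{From an atlas to a normed space}

We need a conditional basis of Hilbert space with projections of norm close to $1$. The example is K.I. Babenko's \cite{Ba}, and the estimate follows H. Helson and G. Szeg\H o \cite{HS}.

\begin{lem}\label{bab}
Let $0<\delta<1$ and $\gamma>0$. There are $r\in\N$ and a Euclidean norm $\|\cdot\|_*$ on $\R^r$ with the following properties.
\begin{enumerate}
\item The projections onto the coordinates $\{j,\dots,r\}$ have norm at most $1+\delta$, and $|c_l|\le4\|c\|_*$ for all $c$ and $l$.
\item There are a vector $g$ and a functional $g^*$, both of norm one, with $g_lg_l^*\ge0$, $\sum_lg_lg^*_l=1$ and $\sum_l(g^*_l)^2\le\gamma^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\alpha\in(0,1)$ with $\cos(\alpha\pi/2)\ge1/(1+\delta)$, and put $w(t)=|1-e^{it}|^\alpha$. Let $\|c\|_*^2=\int|\sum_lc_le^{ilt}|^2w$, with normalized measure on the circle. Write $(1-e^{it})^\alpha=we^{i\theta}$, where $|\theta|\le\alpha\pi/2$.

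If $f$ has frequencies $l\ge j$ and $f'$ has frequencies $l<j$, then $\int f\bar f'we^{i\theta}=0$ by analyticity. Also $|1-\cos(\alpha\pi/2)e^{i\theta}|\le\sin(\alpha\pi/2)$. Hence $|\int f\bar f'w|\le\sin(\alpha\pi/2)\|f\|_*\|f'\|_*$, and so $\|f+f'\|_*\ge\cos(\alpha\pi/2)\|f\|_*$. The unit vectors have squared norm $\int w\ge\exp\int\log w=1$. This gives (1).

By Fej\'er's theorem, $\|(1,\dots,1)\|_*^2/r\to w(0)=0$. So for large $r$ the Gram matrix has an eigenvalue $\gamma_0^2\le\gamma^2$. Let $g$ be a corresponding eigenvector with $\|g\|_*=1$, and put $g^*=\gamma_0^2g$.
\end{proof}

We also use the Johnson--Lindenstrauss lemma \cite{JL} in the following standard form. There is a constant $C_0$ such that, given $m$ subspaces of dimension at most $d$ in a Euclidean space, $0<\eta<1$, and $N\ge C_0\eta^{-2}(d+\log m)$, some linear map $\Pi$ into $\ell_2^N$ satisfies
\begin{equation}\label{jl}
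|\langle\Pi u,\Pi v\rangle-\langle u,v\rangle|\le\eta|u||v|
\end{equation}
whenever $u$ and $v$ lie in the same one of these subspaces. This follows from the concentration of the singular values of a Gaussian matrix \cite[Theorem II.13]{DS} and a union bound.

\begin{thm}\label{transfer}
Let $0<\delta<1$, $D\ge1$ and $p\in\N$. There is $K$ with the following property. Let $n\ge K$ be an integer, and let $A\subset\HH$ carry an $(n^K,\lambda)$-atlas, where $\lambda\ge1$. Let $\mathcal B$ be a set of compatible vectors of norm at most $D$, and assume $|A|,|\mathcal B|\le e^n$. Then there are a finite dimensional $K$-Euclidean space $Z$ and a linear map $U:\HH\to Z$ such that:
\begin{enumerate}
\item If $|S|\le2$, $v\in\spa S$ and $b\in\mathcal B$, then
\[
|\langle b,v\rangle|-3\delta q_S(v)\le\|Uv\|\le q_S(v).
\]
\item For every real $N\ge1$ there is a projection $P$ on $Z$, of corank at most $N$, with $h_d(P)\le(1+19\delta)\lambda$ for all $d\le\max\{N,n\}^p$. If $N<n$, then $P$ is the identity.
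\end{enumerate}
\end{thm}

\begin{proof}
\emph{The parameters.} Apply Lemma \ref{bab} with $\gamma=\delta^2/(2D)$. Choose $J\ge1$ with $(1+\delta)^J\ge\sqrt r$. Let $w_s=w_0(1+\delta)^s$ for $0\le s\le J$, normalized by $\sum_sw_s^{-2}=1$. Then $w_J\ge\sqrt r$. Put
\[
\eta=\min\{\delta/D,1/(2\sqrt r)\},\qquad N_0=n,\qquad N_l=N_{l-1}^{2pJ+2}\quad(1\le l\le r).
\]
Take $K\ge\max\{(2pJ+2)^r,\ 9C_0\eta^{-2},\ 9r\}$. Then $N_r\le n^K$.

Consider the subspaces $\spa(S\cup\{b\})$ with $S\subset A$, $|S|\le2N_{l-1}^{2pJ}$ and $b\in\mathcal B\cup\{0\}$. Their dimension plus the logarithm of their number is at most $9nN_{l-1}^{2pJ}$. So there is $\Pi_l:\HH\to\ell_2^{N_l}$ satisfying \eqref{jl} on all of them. Let $Z=\bigoplus_{l=1}^r\ell_2^{N_l}$, with Euclidean norm $|\cdot|$, and let $\Pi=\bigoplus_l\Pi_l:\HH^r\to Z$. On both $\HH^r$ and $Z$, let $P_j$ be the projection onto the components $l\ge j$. It commutes with $\Pi$.

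\emph{The norm.} For $0\le s\le J$, an \emph{$s$-atom} is a vector $v=(v_l)\in\HH^r$ together with sets $S_l\subset A$ such that
\[
v_l\in\spa S_l,\qquad|S_l|\le2N_{l-1}^{2ps}.
\]
The union $S$ of the $S_l$ has at most $N_r$ elements. The \emph{cost} of the atom is the norm $\|v\|_S$ of $v$ in the Hilbert tensor product of $(\R^r,\|\cdot\|_*)$ and $(\spa S,q_S)$. Expanding in a $q_S$-orthonormal basis shows that
\[
\|P_jv\|_S\le(1+\delta)\|v\|_S,\qquad|v_l|\le q_S(v_l)\le4\|v\|_S .
\]
The inequality $q_S\le\lambda q_{S'}$ also passes to these tensor norms.

For $x\in Z$, let $\|x\|_s\in[0,\infty]$ be the infimum of the total cost over all representations of $x$ as a finite sum of vectors $\Pi v$, with each $v$ an $s$-atom. By \eqref{jl},
\begin{equation}\label{comp}
|(P_l-P_{l+1})x|\le8\|x\|_s,\qquad|x|\le8\sqrt r\,\|x\|_s .
\end{equation}
The norm of $Z$ is defined by
\[
\|x\|^2=\inf\Big\{\delta^2|y|^2+\sum_{s=0}^Jw_s^2\|x_s\|_s^2:\ x=y+\sum_{s=0}^Jx_s\Big\}.
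\]
By \eqref{comp} and the Cauchy--Schwarz inequality, $\|x\|\le\delta|x|\le(1+8\sqrt r)\|x\|$. So $Z$ is $K$-Euclidean.

\emph{Proof of (2).} If $N\ge\dim Z$, take $P=0$. Otherwise let $j$ be least with $N_1+\dots+N_j>N$, and take $P=P_j$. Its corank is at most $N$, it is the identity if $N<n$, and $d\le(2N_j)^p\le N_j^{2p}$.

Let $T$ be a contraction on $\ell_2^d$. We extend all norms to $d$-tuples by taking $\ell_2$-sums. We claim that for $s<J$ and $x\in Z^d$,
\begin{equation}\label{shift}
\|TP_{j+1}x\|_{s+1}\le(1+\delta)\lambda\|x\|_s .
\end{equation}
If $\|x^i\|_s<t_i$, then $x^i$ is a convex combination of images of $s$-atoms of cost at most $t_i$. Multiplying the convex weights, we write the tuple $x$ as a convex combination of tuples $(\Pi v^i)_i$, where $v^i$ is an $s$-atom of cost at most $t_i$. It suffices to treat one such tuple.

Let $S^i_l$ be the sets belonging to $v^i$. Put $S_l=\bigcup_iS^i_l$ for $l>j$, put $S_l=\emptyset$ for $l\le j$, and let $S=\bigcup_lS_l$. For $l>j$ we have $d\le N_{l-1}^{2p}$, so $|S_l|\le2N_{l-1}^{2p(s+1)}$. Hence each entry of $T(P_{j+1}v^i)_i$ is an $(s+1)$-atom with these sets. By the atlas inequality, $\|P_{j+1}v^i\|_S\le\lambda(1+\delta)t_i$. Since $\|\cdot\|_S$ is Euclidean, $T$ acts contractively on tuples in this norm. This proves \eqref{shift}.

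Now let $x=y+\sum_sx_s$ be a decomposition of a $d$-tuple, and put $\Sigma^2=\sum_sw_s^2\|x_s\|_s^2$. Then
\[
TP_jx=y'+\sum_{s<J}TP_{j+1}x_s,\qquad y'=T\Big(P_jy+\sum_{s<J}(P_j-P_{j+1})x_s+P_jx_J\Big).
\]
By \eqref{comp},
\[
|y'|\le|y|+8\sum_{s<J}\|x_s\|_s+8\sqrt r\,\|x_J\|_J\le|y|+16\Sigma .
\]
Use $y'$ as the Euclidean part, and $TP_{j+1}x_s$ as the part of index $s+1$. By \eqref{shift},
\[
\|TP_jx\|^2\le(\delta|y|+16\delta\Sigma)^2+(1+\delta)^4\lambda^2\Sigma^2\le(1+19\delta)^2\lambda^2\big(\delta^2|y|^2+\Sigma^2\big).
\]
Taking the infimum over the decompositions proves (2).

\emph{Proof of (1).} Put $Uv=\Pi(g_1v,\dots,g_rv)$. If $v\in\spa S$ and $|S|\le2$, then $(g_lv)_l$, with all sets equal to $S$, is an $s$-atom of cost $q_S(v)$ for every $s$. The decomposition $x_s=w_s^{-2}Uv$ gives $\|Uv\|\le q_S(v)$.

For $b\in\mathcal B$, define a functional on $Z=\bigoplus_l\ell_2^{N_l}$ by
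\[
\tilde b\big((y_l)_l\big)=\sum_lg_l^*\langle\Pi_lb,y_l\rangle .
\]
Then $|\tilde b(y)|\le2D\gamma|y|=\delta^2|y|$. Let $v$ be an atom. Since $b$ is compatible and $g^*$ has norm one, $|\sum_lg^*_l\langle b,v_l\rangle|\le\|v\|_S$. By \eqref{jl}, this sum differs from $\tilde b(\Pi v)$ by at most $4\eta\sqrt r\,\gamma D\|v\|_S\le\delta\|v\|_S$. So $|\tilde b(x)|\le(1+\delta)\|x\|_s$ for all $s$, and therefore $\tilde b$ has norm at most $1+2\delta$ on $Z$.

Finally, the numbers $g_lg_l^*$ are convex weights, so \eqref{jl} gives
\[
|\tilde b(Uv)-\langle b,v\rangle|\le\eta D|v|\le\delta q_S(v).
\]
The lower estimate in (1) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{block}]
Put $z=e^{-1/L}$ and $\delta=\e/40$. Take $D,c,g_0$ from Proposition \ref{atlas}, and let $K'$ be the constant of Theorem \ref{transfer} for $\delta,D,p$. Let $K=\max\{3,g_0,K',K'/c\}$.

If $G$ and $n$ are as in the statement, Proposition \ref{atlas} gives an $(n^{K'},1+\delta)$-atlas and at most $|G|^2\le e^n$ compatible vectors. Apply Theorem \ref{transfer}. Part (2) follows because $(1+19\delta)(1+\delta)\le1+\e$.

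For part (1), put $f(u)=\sqrt{L/2}\,Ue_u$. For $u\neq v$, the ratio of $\|f(u)-f(v)\|$ to $\big(L(1-e^{-\rho(u,v)/L})\big)^{1/2}$ lies between $1-7\delta$ and $1+\delta$. It remains to note that, for $0\le t\le\infty$,
\[
(1-e^{-1})\min\{t,L\}\le L(1-e^{-t/L})\le\min\{t,L\}.\qedhere
\]
\end{proof}

\end{document}
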